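\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{clm}{Claim}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\calC}{\mathcal C}
\newcommand{\bnu}{\bar\nu}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}

\title{Sharpness on both sides of the percolation transition\\ in the contact process on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The upper invariant measure of the contact process on $\Z^d$ has an infinite occupied cluster when the infection rate exceeds a threshold $\la_p$. Van den Berg proved that for $d=2$ the cluster size has an exponential tail below $\la_p$.

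We show that in every dimension $d\ge2$ the transition is sharp on both sides. Below $\la_p$ the cluster size has an exponential tail. Above $\la_p$ the probability that the origin lies in a finite cluster of size at least $n$ is $\exp(-\Theta(n^{(d-1)/d}))$, the radius of a finite cluster has an exponential tail, and for $d\ge3$ thick slabs percolate.

The statement below $\la_p$ has content only if $\la_p$ is strictly larger than the survival threshold $\la_c$. Liggett and Steif asked whether this is so. We prove that it is in all sufficiently high dimensions.
\end{abstract}

\section{Introduction and statement of the main results}

In the contact process on $\Z^d$ with infection rate $\la$, every vertex is either occupied or vacant. An occupied vertex becomes vacant at rate $1$, and a vacant vertex becomes occupied at rate $\la$ times its number of occupied neighbors. If all vertices are initially occupied, the law of the process decreases to the upper invariant measure $\bnu_\la$. This measure is stochastically increasing in $\la$. It is concentrated on the empty configuration below the survival threshold $\la_c$ and is nontrivial above it. We assume $d\ge2$ throughout.

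Let $\calC$ be the occupied cluster of the origin, and let
\[
\la_p:=\sup\{\la:\bnu_\la(|\calC|=\infty)=0\}\ \ge\ \la_c .
\]
Liggett and Steif \cite{LS} proved that $\la_p<\infty$. Van den Berg \cite{vdB}, motivated by models for vegetation patterns, proved that for $d=2$ and $\la<\la_p$ the size of $\calC$ has an exponential tail; see \cite{BBH} for planar variants. His theorem raises three questions. Does it hold for $d\ge3$? Is the transition also sharp from above? And is the interval $(\la_c,\la_p)$, on which the theorem says something, nonempty? We first review what is known.

For the first question, the OSSS inequality \cite{OSSS}, as used by Duminil-Copin, Raoufi and Tassion \cite{DRT1,DRT2}, has removed the need for planarity in many dependent models. A preprint of Beekenkamp \cite{Bee} takes this route for $\bnu_\la$. It states subcritical sharpness in all dimensions, together with a mean-field lower bound on the density of the infinite cluster.

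Supercritical sharpness for independent percolation on $\Z^d$ rests on the theorem of Grimmett and Marstrand \cite{GM}; the tail of the volume of a finite cluster is due to Kesten and Zhang \cite{KZ}. Recently Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST} found a proof for all transitive graphs. Dependent models have been treated one at a time, for instance the Gaussian free field \cite{DGRS} and Voronoi percolation \cite{DS}. We know of no such result for $\bnu_\la$ when $d\ge3$.

The third question was asked in \cite{LS}. R\'ath and Valesin \cite{RV} answered the analogous question for the spread-out process with large range, and noted that their method does not reach the nearest-neighbor process even in high dimensions. Fernley and Jacob \cite{FJ} recently settled it on regular trees, and list it as open on $\Z^d$.

Our main results are the following. Here $B_n=[-n,n]^d\cap\Z^d$.

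\begin{theorem}\label{main}
Let $d\ge2$ and $\la\ne\la_p$. There are $c,C>0$ such that the following holds for all $n\ge1$.
\begin{enumerate}
\item[(a)] If $\la<\la_p$, then $\bnu_\la(|\calC|\ge n)\le Ce^{-cn}$.
\item[(b)] If $\la>\la_p$, then
\begin{gather}
\exp(-Cn^{(d-1)/d})\le\bnu_\la(n\le|\calC|<\infty)\le C\exp(-cn^{(d-1)/d}),\label{vol}\\
\bnu_\la(\calC\not\subset B_n,\ |\calC|<\infty)\le Ce^{-cn}.\label{rad}
\end{gather}
If moreover $d\ge3$, the occupied set percolates in $\Z^2\times[-M,M]^{d-2}$ for some $M$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{strict}
There are absolute constants $c,C>0$ such that for all sufficiently large $d$
\[
(2d-1)\la_c\le1+\frac C{d^2}<1+\frac c{d\log d}\le(2d-1)\la_p .
\]
In particular $\la_c<\la_p$.
\end{theorem}

The new results are Theorem \ref{main}(b) and Theorem \ref{strict}. In view of \cite{Bee} we claim no priority for part (a), which our method gives along the way and independently of that paper. We do not prove that $\la_c<\la_p$ in low dimensions, and we do not determine what happens at $\la=\la_p$.

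Section \ref{prelim} contains preliminaries. Theorem \ref{main} is proved in Section \ref{pf1}. We place $\bnu_\la$ between two finite-range models and show that a small increase of $\la$ compensates for the difference between them. The interpolation is in the spirit of \cite{AG,DGRS}. However, the local surgery used there is replaced by the Harris and Poincar\'e inequalities, which makes the argument short. For the finite-range models we adapt the arguments of \cite{DERST} and of Benjamini and Tassion \cite{BT}. Theorem \ref{strict} is proved in Section \ref{pf2}, which uses from the earlier sections only the space--time diagram and Lemma \ref{fs}.

We identify a configuration with its set of occupied vertices. Distances are taken in the sup norm, and $V^{[r]}$ is the set of vertices within distance $r$ of $V$. We put $B_r(x)=x+B_r$ and $\partial B_r(x)=\{y:|y-x|=r\}$. Paths are nearest-neighbor paths, and $U\lra V$ means that a path of occupied vertices joins $U$ to $V$. A random set \emph{percolates} if $\P(0\lra\infty)>0$. It is \emph{$k$-dependent} if its restrictions to any two sets at distance larger than $k$ are independent. Stochastic domination is written $\preceq$. The \emph{blocks} at scale $N$ are the sets $Q_y=Ny+\{0,\dots,N-1\}^d$, $y\in\Z^d$. Finally, $\gamma(r,q)$ denotes $Z^{[r]}$, where the set $Z$ of \emph{centers} is a Bernoulli set of density $q$, independent of everything else.

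\section{Preliminaries}\label{prelim}

\subsection{Contact process ingredients}

We use the space--time diagram (see \cite{Li99}) with a parameter $s\in\mathbb R$. On each time axis $\{x\}\times[0,\infty)$ there are recovery marks $*$ at rate $e^{-s}$, and arrows to each neighbor at rate $e^s$. This is a time change of the process with $\la=e^{2s}$. We write $s_c,s_p$ for the values corresponding to $\la_c,\la_p$. An \emph{active path} moves upward in time, avoids the $*$'s and may follow arrows. We write $(x,t)\to\infty$ if active paths from $(x,t)$ reach all later times. By self-duality,
\[
\eta:=\{x:(x,0)\to\infty\}
\]
has law $\bnu_\la$. Let $\xi^x_t$ be the process started from $\{x\}$, and let $\tau$ be the extinction time of $\xi^0$. We use two known facts, valid for every $\la>\la_c$.
\begin{itemize}
\item[(F1)] $\P(t<\tau<\infty)\le Ce^{-ct}$ (\cite[Part I, Theorem 2.30]{Li99}, based on \cite{BG}).
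\item[(F2)] $\bnu_\la$ dominates a product measure of positive density (\cite[Corollary 4.1]{LS}).
\end{itemize}

We approximate $\eta$ by models of the following kind. Let $(M,\mu)$ be a finite measure space, split into a positive part $M^+$ and a negative part $M^-$. Under $\P_s$ each vertex carries an independent Poisson process on $M$, called its \emph{column}. The intensity $\mu_s$ is $e^s\mu$ on $M^+$ and $e^{-s}\mu$ on $M^-$. A function of the columns is \emph{monotone} if adding a positive point cannot decrease it and adding a negative point cannot increase it. Monotone events are positively correlated by Harris's inequality, also after conditioning on some of the columns.

A \emph{local model of range $L$} is a random set $\zeta$ with two properties. First, $1\{x\in\zeta\}$ is a fixed monotone, not a.s.\ constant function of the columns in $B_L(x)$. Second, the law of $\zeta$ is invariant under the symmetries of $\Z^d$ for every $s$. Such a model is $2L$-dependent and stochastically increasing in $s$. We write $\zeta[s]$ for a sample under $\P_s$, and likewise $\eta[s]$.

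\begin{lem}\label{sand}
Every nondegenerate interval in $(s_c,\infty)$ contains an interval $[a,b]$, $a<b$, for which there are local models $\zeta_L^-\subset\zeta_L^+$ of range $L=1,2,\dots$, built from the same columns, such that
\begin{enumerate}
\item[(i)] $\eta[s]\preceq\zeta_L^+[s]$ for all $s$, and $\zeta_L^-[s]\preceq\eta[s]$ for $s\in[a,b]$;
\item[(ii)] $\ep_L:=\sup_{s\in[a,b]}\P_s(0\in\zeta_L^+\setminus\zeta_L^-)\le Ce^{-c\sqrt L}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the given interval $J$ is compact. Put $T=\sqrt L$. The column of $x$ consists of the $*$'s on $\{x\}\times[0,T]$, which are negative, and of the arrows leaving this segment and a Poisson$(\alpha e^s)$ number of \emph{flags}, which are positive. By (F2) we can choose $\alpha>0$ so that the set of flagged vertices is dominated by $\eta[s]$ for all $s\in J$.

Let $x\in\zeta_L^+$ if an active path from $(x,0)$ reaches time $T$, or reaches $\partial B_L(x)$ earlier. Let $x\in\zeta_L^-$ if an active path from $(x,0)$ reaches a flagged vertex at time $T$ without visiting $\partial B_L(x)$. Clearly $\eta\subset\zeta_L^+$. The set $\{y:(y,T)\to\infty\}$ has the law of $\eta$ and is independent of the marks before time $T$. It dominates the flagged set, so (i) follows.

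Fix $s\in J$, and let $\rho>0$ be the density of flagged vertices. Counting sequences of $L$ arrows gives
\[
\P_s(0\in\zeta_L^+\setminus\zeta_L^-)\le\frac{(2de^sT)^L}{L!}+\E_s\big[(1-\rho)^{|\xi_T^0|};\,\xi_T^0\ne\emptyset\big].
\]
After time $T$, each vertex meets a $*$ before any outgoing arrow with probability $\beta=1/(1+2d\la)$, independently. Hence $\E_s[\beta^{|\xi^0_T|};\xi^0_T\neq\emptyset]\le\P_s(T<\tau<\infty)$. Choose $\vartheta\in(0,1]$ with $1-\rho\le\beta^\vartheta$. By Jensen's inequality and (F1), the expectation in the display is at most $(Ce^{-cT})^\vartheta$. So $J$ is covered by the sets
\[
\{s\in J:\P_s(0\in\zeta_L^+\setminus\zeta_L^-)\le ke^{-\sqrt L/k}\text{ for all }L\},\qquad k=1,2,\dots.
\]
These sets are closed, so by Baire's theorem one of them contains an interval.
\end{proof}

\subsection{Finite-size criteria}

We use the standard fact that a graph of degree at most $\Delta$ has at most $(e\Delta)^k$ connected sets of size $k$ containing a given vertex. In the first criterion the dependence on $d$ will matter.

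\begin{lem}\label{fs}
Let $\omega$ be a translation invariant, $2N$-dependent random set with $\P(B_N\lra\partial B_{2N})\le100^{-d}$. Then the size of the cluster of the origin has an exponential tail.
\end{lem}

\begin{proof}
Let $D$ be the connected set of those $y$ for which the cluster meets $Q_y$. If the cluster is larger than $|B_{2N}|$, then $B_N(Ny)\lra\partial B_{2N}(Ny)$ for every $y\in D$. If $|D|\ge13^dk$, we can greedily choose $y_1=0,y_2,\dots,y_k\in D$, each at distance exactly $7$ from the set of its predecessors. There are at most $(e15^d)^k$ such sets, and for each of them the $k$ crossing events are independent. Since $e15^d100^{-d}<1$, the lemma follows.
\end{proof}

Let $I_p$ be the union of the infinite clusters of Bernoulli site percolation with density $p$. Call a random set $\omega$ \emph{$(N,p)$-robust} if, for the blocks at scale $N$,
\[
I_p\preceq\{y:Q_y\text{ meets an infinite cluster of }\omega\}.
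\]
This property passes to every set that dominates $\omega$. The next criterion is a version of the merging argument of \cite{BT}; see also \cite{DGRS}.

\begin{lem}\label{merge}
Let $p<1$ be close to $1$ and $N\ge N_0(d,p)$. Let $u\ge1$ be an integer, and let $\kappa\in(0,1]$ satisfy $u/\kappa\le\sqrt N$. Suppose that
\begin{enumerate}
\item[(i)] $\omega$ is translation invariant and $N$-dependent, and $\P(B_u\nlra\partial B_{10N}\text{ in }\omega)\le N^{-2d}$;
\item[(ii)] $\gamma=\gamma(r,q)$ with $r\le3u$, and any two given vertices of $B_{u+1}$ are joined in $\gamma\cap B_{u+1}$ with probability at least $\kappa$.
\end{enumerate}
Then $\omega\cup\gamma$ is $(N,p)$-robust, and it percolates in $\Z^2\times[-5N,5N]^{d-2}$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the family of clusters of $\omega\cap B_{5N}$ that meet $\partial B_{5N}$. Call the origin \emph{good} if
\begin{enumerate}
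\item[(G1)] $B_u(x)\lra\partial B_{6N}$ in $\omega$ for every $x\in B_{4N}$, and
\item[(G2)] all members of $\mathcal K$ that meet $B_{3N}$ lie in one cluster $K_0$ of $(\omega\cup\gamma)\cap B_{5N}$.
\end{enumerate}
Define goodness of $y$, and $K_y$, by translating by $Ny$. If $y$ is good, then $K_y$ meets $Q_y$. If $y$ and a neighbor $y'$ are good, the starting point of a path from $B_u(Ny)$ to $\partial B_{6N}(Ny)$ lies in $K_y\cap K_{y'}$. The set of good vertices is $13$-dependent. By the Liggett--Schonmann--Stacey theorem \cite{LSS} it therefore suffices to show that $\P(0\text{ is good})\to1$ as $N\to\infty$, uniformly in the data.

By (i), (G1) fails with probability at most $|B_{4N}|N^{-2d}$. Fix $\omega$ satisfying (G1). Put $k=\lceil\log_2|B_{5N}|\rceil$, $w=\lfloor N/k\rfloor$ and $V_i=B_{4N-iw}$ for $0\le i\le k$. Two members of $\mathcal K$ are in the same \emph{$i$-class} if they are joined inside $B_{5N}$ by $\omega$ and the balls of $\gamma$ centered outside $V_i$. Let $n_i$ be the number of $i$-classes with a member that meets $V_i$.

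Condition on the centers outside $V_i$. Suppose that at least two $i$-classes meet $V_{i+1}$, and let $\mathcal A$ be one of them. Every sphere $\partial B_j\subset V_i\setminus V_{i+1}$ then meets members of $\mathcal A$ and of $\mathcal K\setminus\mathcal A$. The sphere is connected, and by (G1) each of its vertices is within distance $u$ of a member of $\mathcal K$. So it contains a vertex $x$ such that $B_{u+1}(x)$ meets members of both $\mathcal A$ and $\mathcal K\setminus\mathcal A$. We can choose at least $w/(12u)$ such vertices with the boxes $B_{u+1+r}(x)$ disjoint and contained in $V_i\setminus V_{i+1}$. By (ii), the probability that $\mathcal A$ is not joined at stage $i+1$ to another $i$-class meeting $V_i$ is at most
\[
e^{-\kappa w/(12u)}\le e^{-\sqrt N/(13k)}.
\]
A union bound over classes and stages shows that, with probability tending to $1$, $n_{i+1}\le\max(1,n_i/2)$ for all $i<k$. Then $n_k\le1$, which implies (G2).
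\end{proof}

\subsection{Influence and sharp-threshold results}

Let $f$ be a monotone indicator function of finitely many columns. Define the influence of the column at $x$ by $J_x=\int\E_s|D_{x,v}f|\,\mu_s(dv)$, where $D_{x,v}f$ is the change in $f$ caused by adding the point $v$ to that column. Russo's formula and the Poincar\'e inequality for Poisson processes \cite[Chapters 18 and 19]{LP} give
\begin{equation}\label{RP}
\partial_s\E_sf=\sum_xJ_x,\qquad
\E_s\operatorname{Var}(f\mid\text{columns outside }\Lambda)\le\sum_{x\in\Lambda}J_x .
\end{equation}
Since $\min(p,1-p)\le2p(1-p)$, summing over translates of a box gives the following.

\begin{lem}\label{poinc}
Let the event $A$ depend on finitely many columns and on independent auxiliary variables whose law does not involve $s$. Assume that $A$ is monotone for each value of the auxiliary variables. Let $p_x$ be the conditional probability of $A$ given the auxiliary variables and the columns outside $B_r(x)$. Then
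\[
\sum_x\E_s\min(p_x,1-p_x)\le2|B_r|\,\partial_s\P_s(A).
\]
\end{lem}

The next lemma gives comparisons of the kind studied in \cite{BHS}.

\begin{lem}\label{sprink}
Let $\zeta$ be a local model, $s<s'$ and $r\ge0$. For all small $q>0$,
\[
\zeta[s]\cup\gamma(r,q)\preceq\zeta[s']\qquad\text{and}\qquad\zeta[s]\preceq\zeta[s']\setminus\gamma(0,q).
\]
\end{lem}

\begin{proof}
Let $L$ be the range, and let $A$ be an increasing event depending on finitely many vertices. Put $\omega=\zeta\cup\gamma(r,q)$ and $F(s,q)=\P_s(\omega\in A)$. For $q\le1/2$, Russo's formula gives
\[
\partial_qF\le2\sum_x\P_s(\omega\notin A,\ \omega\cup B_r(x)\in A).
\]
Condition on the centers and on the columns outside $B_{r+L}(x)$. Let $w_x$ be the conditional probability of the $x$th event and $p_x$ that of $\{\omega\in A\}$. Then $w_x\le1-p_x$, and Harris's inequality gives $p_x\ge w_x\P_s(B_r\subset\zeta)$. By Lemma \ref{poinc}, $\partial_qF\le C\partial_sF$ for parameters in $[s,s']\times[0,1/2]$, with $C$ independent of $A$. Integrating along a segment gives $F(s,q)\le F(s+Cq,0)$ for small $q$. This is the first assertion.

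For the second, take $\omega=\zeta\setminus\gamma(0,q)$ and the events $\{\omega\in A,\ \omega\setminus\{x\}\notin A\}$. Now $w_x\le p_x$ and $1-p_x\ge w_x\P_s(0\notin\zeta)$. So $-\partial_qF\le C\partial_sF$, and we conclude in the same way.
\end{proof}

\begin{lem}\label{osss}
If a local model does not percolate at $s'$, then its cluster size has an exponential tail at every $s<s'$.
\end{lem}

\begin{proof}
This is the argument of \cite{DRT1,DRT2}. Let $f=1\{0\lra\partial B_n\}$, $\theta_n=\E_sf$ and $\theta_0=1$. For $1\le k\le n$, determine $f$ by exploring in $B_n$ the clusters that meet $\partial B_k$. The column at $x$ is inspected only if $x$ is within distance $L$ of $\partial B_k$ or $B_{L+1}(x)\lra\partial B_k$. The probabilities $\delta_x(k)$ of inspection therefore satisfy $\sum_k\delta_x(k)\le C\sum_{j<n}\theta_j$.

The OSSS inequality states that $\operatorname{Var}f\le\sum_x\delta_x(k)\mathrm{Inf}_x$, where $\mathrm{Inf}_x$ is the probability that resampling the column at $x$ changes $f$. By \eqref{RP}, $\mathrm{Inf}_x\le2J_x$. Sum over $k$ and use $1-\theta_n\ge\P_s(0\notin\zeta)$. This gives
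\[
\theta_n'\ge c\,n\theta_n\Big/\sum_{j<n}\theta_j
\]
on compact parameter intervals. By \cite[Lemma 3.1]{DRT1}, this inequality implies that there is a threshold below which $\theta_n$ decays exponentially and above which $\lim\theta_n>0$. So $\theta_n(s)$ decays exponentially, and Lemma \ref{fs} applies for large $N$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf1}

The key step is to pass from the upper approximation to the lower one.

\begin{prop}\label{local}
Let $[a,b]$ and $\zeta_L^\pm$ be as in Lemma \ref{sand}. If $\zeta^+_L[a]$ percolates for every $L$, then $\zeta_L^-[b]$ percolates for all large $L$.
\end{prop}

\begin{proof}
Throughout, $L$ is large and we omit it from $\zeta^\pm_L$.

We start with a polynomial lower bound on connections, using a reflection argument as in \cite{Cerf}. By Lemma \ref{fs}, $\P_a(B_{3L}\lra\partial B_{6L}\text{ in }\zeta^+)>100^{-d}$. A union bound and Lemma \ref{sand}(ii) give $\P_a(0\lra\partial B_{3L}\text{ in }\zeta^-)\ge L^{-d-1}$. So for each $k\le3L$ some vertex of $B_k$ with first coordinate $k$ is joined to $0$ in $\zeta^-\cap B_k$ with probability at least $L^{-2d-1}$. Reflecting and using Harris's inequality, $0\lra2ke_1$ in $\zeta^-\cap B_{2k}$ with probability at least $L^{-4d-2}$. One more occupied vertex handles odd distances. Changing one coordinate at a time, we get
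\begin{equation}\label{twopt}
\P_s(v\lra v'\text{ in }\zeta^-\cap B_{10L})\ge L^{-d(5d+3)},\qquad v,v'\in B_{3L},\ s\ge a .
\end{equation}

Next we derive a gluing inequality. Let $A=\{0\lra\partial B_n\}$. Let $\omega\supset\zeta^-$ be a monotone function of the columns, which may also depend on auxiliary variables. Let $\P^x$ denote $\P_s$ conditioned on the auxiliary variables and the columns outside $B_r(x)$, where $r\ge11L$ and $s\ge a$. Put $p_x=\P^x(\omega\in A)$.

Suppose that $\omega\cup B_{3L}(x)\in A$ but $\omega\notin A$. Consider the first and last visits of a connecting path to $B_{3L}(x)$. They give $v,v'\in B_{3L}(x)$ such that $0\lra v$ and $v'\lra\partial B_n$ in $\omega\cup\{v,v'\}$. For fixed $v,v'$ this last event is monotone. Together with $\{v\lra v'\text{ in }\zeta^-\cap B_{10L}(x)\}$ it implies $\omega\in A$. By Harris's inequality, \eqref{twopt} and a union bound over $v,v'$,
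\begin{equation}\label{glue}
\P^x(\omega\cup B_{3L}(x)\in A)\le L^\alpha p_x,\qquad \alpha:=d(5d+3)+2d+1 .
\end{equation}

Now let $s_*=(a+b)/2$ and $N=L^{2\alpha+2d+6}$, and take $n>20N$. There are two cases.

\smallskip
\emph{Case 1: $\P_{s_*}(B_{2L}\nlra\partial B_{10N}\text{ in }\zeta^+)\ge N^{-3d}$.} The same bound then holds for all $s\le s_*$. Put $\omega=\zeta^-\cup(\zeta^+\cap\gamma(0,q))$ and $F(s,q)=\P_s(\omega\in A)$, for $s\in[a,s_*]$ and $q\in[0,1]$.

Let $E_x$ be the event that $\omega\cup B_{2L}(x)\in A$ and $\omega\setminus B_{2L}(x)\notin A$. It occurs whenever $x$ is pivotal, and it does not depend on the columns in $B_L(x)$. Therefore
\[
\partial_qF=\sum_x\P_s(x\in\zeta^+\setminus\zeta^-,\ x\text{ is pivotal for }A)\le\ep_L\sum_x\P_s(E_x).
\]
Take $r=10N+L$. By \eqref{glue}, $\P^x(E_x)\le L^\alpha p_x$. On the other hand, a path from $0$ to $\partial B_n$ cannot stay inside $B_{10N}(x)$. So $\omega\notin A$ whenever $\omega\setminus B_{2L}(x)\notin A$ and $B_{2L}(x)\nlra\partial B_{10N}(x)$ in $\zeta^+$. Both of these events are decreasing, and hence $1-p_x\ge N^{-3d}\P^x(E_x)$. By Lemma \ref{poinc},
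\[
\partial_qF\le2\ep_LN^{3d}|B_r|\,\partial_sF\le(s_*-a)\,\partial_sF ,
\]
because $N$ is polynomial in $L$. Integrating from $(a,1)$ to $(s_*,0)$ gives $F(s_*,0)\ge F(a,1)$. Letting $n\to\infty$ shows that $\zeta^-[s_*]$ percolates.

\smallskip
\emph{Case 2: the opposite inequality holds.} Then
\[
\P_{s_*}(B_{2L}\nlra\partial B_{10N}\text{ in }\zeta^-)\le N^{-3d}+|B_{10N}|\ep_L\le N^{-2d}.
\]
Put $q_0=L^{-\alpha-d-1}$. Lemma \ref{merge}, with $u=2L$ and $\kappa=q_0$, shows that $\zeta^-[s_*]\cup\gamma(3L,q_0)$ percolates.

Now put $\omega=\zeta^-\cup\gamma(3L,q)$ and $F(s,q)=\P_s(\omega\in A)$, and take $r=11L$. By \eqref{glue},
\[
\P^x(\omega\notin A,\ \omega\cup B_{3L}(x)\in A)\le L^\alpha\min(p_x,1-p_x).
\]
As in Lemma \ref{sprink}, it follows that $\partial_qF\le4L^\alpha|B_{11L}|\,\partial_sF$ for $q\le q_0$. Since $4L^\alpha|B_{11L}|q_0\le b-s_*$, we get $F(b,0)\ge F(s_*,q_0)$. So $\zeta^-[b]$ percolates.
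\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $s<s_p$. We may assume that $s_c<s_p$, since otherwise $\eta[s]$ is empty. Choose $[a,b]\subset(\max(s,s_c),s_p)$ as in Lemma \ref{sand}. No $\zeta^-_L[b]$ percolates, because $\zeta_L^-[b]\preceq\eta[b]$. By Proposition \ref{local}, some $\zeta_L^+[a]$ does not percolate. Now apply Lemma \ref{osss} and $\eta[s]\preceq\zeta_L^+[s]$.
\end{proof}

We turn to the supercritical phase. The next proof follows the strategy of \cite{DERST}, with buffer zones added to deal with the dependence.

\begin{prop}\label{isol}
Let $\zeta$ be a local model that percolates at $s_0$, and let $s>s_0$. There is $c>0$ such that $\P_s(B_m\nlra\infty)\le\exp(-cm^{d-1})$ for all large $m$.
\end{prop}

\begin{proof}
Let $L$ be the range, $R=2L+2$ and $R'=2R+1$. Fix $s_1\in(s_0,s)$. By Lemma \ref{sprink} there is $q\in(0,1)$ such that $\sigma:=\zeta[s_1]\setminus\gamma(0,q)$ percolates. Let $Z_1,Z_2,Z_3$ be independent Bernoulli sets of density $\beta$, and put
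\[
\omega=\sigma\cup(Z_1\cup Z_2)^{[R]},\qquad\omega'=\omega\cup Z_3^{[R']}.
\]
By the same lemma we can fix $\beta\in(0,1)$ with $\omega'\preceq\zeta[s]$. For finite $W$ let
\[
\omega_W=(\sigma\setminus W)\cup((Z_1\cup Z_2)\setminus W)^{[R]}\subset\omega,
\]
and let $\Psi(W)$ be the number of vertices of $W^{[R]}$ that lie in infinite clusters of $\omega_W$.

\begin{clm}
There is $c>0$ such that, with $k=\lfloor cm^{d-1}\rfloor$, every finite $W\supset B_m$ satisfies $\P(\Psi(W)\ge k)\ge(1-\beta/2)^k$.
\end{clm}

We first deduce the proposition. Let $U$ be the cluster of $B_m$ in $\omega'\cup B_m$, and let $I$ be the union of the infinite clusters of $\omega$. Let $E$ be the event that $U$ is finite and $|I\cap U^{[R']}|\ge k$. For finite $V$, the event $\{U=V\}$ depends only on $Z_3$, on $\sigma$ in $V^{[1]}$, and on $Z_1,Z_2$ in $W:=V^{[R+1]}$. It is thus independent of $\omega_W$. Since $W^{[R]}=V^{[R']}$, the Claim gives
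\[
\P(E)\ge(1-\beta/2)^k\,\P(|U|<\infty).
\]
If $U$ is finite, no ball centered in $Z_3\cap I$ meets it. So $U$ then equals the cluster $U'$ of $B_m$ in $B_m\cup\omega\cup(Z_3\setminus I)^{[R']}$, and $Z_3$ avoids $I\cap(U')^{[R']}$. Given $\omega$, the set $U'$ is independent of $Z_3\cap I$. Hence $\P(E)\le(1-\beta)^k$. So $\P(|U|<\infty)$ is exponentially small in $k$. If $U$ is infinite, then $B_{m+1}\lra\infty$ in $\omega'$, and the proposition follows.

\smallskip
\emph{Proof of the Claim.} Define $\vartheta\in(0,1]$ by $q^\vartheta=1-(1-q)\beta$. Choose $\delta>0$, then $r$, then $\ell$, such that
\[
2\delta+\delta^\vartheta\le\beta/2,\qquad\P(B_r\nlra\infty\text{ in }\sigma)\le\delta^2,\qquad(1-\beta^{|B_{r+1}|})^\ell\le\delta .
\]
The choice of $r$ is possible because $\sigma$ is ergodic. Let $K_0$ be the complement of a box containing $W^{[R]}$. It suffices to prove the bound for the number of vertices of $W^{[R]}$ joined to $K_0$ in $\omega_W$, and then to let the box grow.

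We enlarge a set $K$ in rounds, starting from $K=K_0$. At all times every vertex of $K\setminus K_0$ is joined to $K_0$ in $\omega_W$. Moreover, $\sigma$ has been revealed only in $K^{[1]}$, $Z_2$ only in $K$, and $Z_1$ only in a set $D$, which grows by at most $\ell|B_{r+1}|$ vertices per round. We stop when $|K\cap W^{[R]}|\ge k$ or when a round fails. We will show that, given the past, a round succeeds with probability at least $1-\beta/2$, and that success increases $|K\cap W^{[R]}|$. This proves the Claim.

Consider one of these at most $k$ rounds. Let $\Omega$ be the finite set $\Z^d\setminus(W\cup K^{[R-1]})$. Given the past, the restrictions to $\Omega$ of $\zeta[s_1]$, $\gamma(0,q)$ and $Z_2$ have their original joint law. Let $\partial_W$ and $\partial_K$ be the sets of vertices of $\Omega$ adjacent to $W$ and to $K^{[R-1]}$, respectively.

Consider the $(2m+1)^{d-1}$ lines in direction $e_1$ that meet $B_m$. On each, take the segment strictly between the last vertex of $W$ and the next vertex of $K^{[R-1]}$. If the segment is empty, the line is within distance $R$ of $K\cap W^{[R]}$, a set with fewer than $k$ elements. Otherwise the segment is a path in $\Omega$ from $\partial_W$ to $\partial_K$. Also $|D|\le k\ell|B_{r+1}|$. So, if $c$ is small, there are $\ell$ nonempty segments at distance more than $r+1$ from $D$ and more than $2r+2$ from each other.

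For $v\in\Omega$ let $S_r(v)$ be the component of $v$ in $\Omega\cap B_r(v)$. Write $S\Rightarrow X$ if $(\sigma\cup S)\cap\Omega$ contains a path from $S$ to $X$. Either $S_r(v)=B_r(v)$, or $S_r(v)$ meets $\partial_W\cup\partial_K$. In both cases $\P(S_r(v)\Rightarrow\partial_W\cup\partial_K)\ge1-\delta^2$. By Harris's inequality, one of the events $S_r(v)\Rightarrow\partial_W$ and $S_r(v)\Rightarrow\partial_K$ has probability at least $1-\delta$. The first is certain at the start of a segment and the second at its end. Hence each of the $\ell$ segments contains a vertex $v$ such that $S=S_{r+1}(v)$ satisfies
\begin{equation}\label{mid}
\P(S\Rightarrow\partial_W)\ge1-\delta,\qquad\P(S\Rightarrow\partial_K)\ge1-\delta .
\end{equation}

These $\ell$ sets are disjoint from each other and from $D$. Reveal $Z_1$ in them. With probability at least $1-\delta$ one of them is contained in $Z_1$. Call the first such set $S$; if there is none, the round fails. Reveal the cluster $X$ of $S$ in $(\sigma\cup S)\cap\Omega$, and reveal $Z_2$ in $X$. The round succeeds if $X$ meets $\partial_W$, and either $S$ or $X\cap Z_2$ meets $\partial_K$. In that case $X\subset\omega_W$, and a ball of radius $R$ in $\omega_W$ joins $X$ to $K$. We then replace $K$ by $K\cup X$, which gains a vertex of $W^{[R]}$.

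It remains to estimate the probability of the second condition when $S\cap\partial_K=\emptyset$. Let $Y$ be the set of vertices of $\zeta[s_1]\cap\partial_K$ adjacent to the cluster of $S$ in $(\sigma\cup S)\cap(\Omega\setminus\partial_K)$. It is independent of $\gamma(0,q)\cap\partial_K$ and of $Z_2$. By \eqref{mid}, $\E q^{|Y|}\le\delta$. So by Jensen's inequality
\[
\P(Y\cap\sigma\cap Z_2=\emptyset)=\E q^{\vartheta|Y|}\le\delta^\vartheta .
\]
The round therefore fails with probability at most $2\delta+\delta^\vartheta\le\beta/2$.
\end{proof}

\begin{prop}\label{robust}
Let $s>s_p$ and $p<1$. There are $N\ge2$ and $q>0$ such that $\eta[s]\setminus\gamma(0,q)$ is $(N,p)$-robust. If $d\ge3$, then $\eta[s]$ percolates in a slab.
\end{prop}

\begin{proof}
We may assume that $p$ is close to $1$. Choose $[a,b]\subset(s_p,s)$ as in Lemma \ref{sand}.

Let $d\ge3$, and fix $a<s_0<s_1<s_2<b$. Every $\zeta_L^+[a]$ percolates. By Proposition \ref{local}, applied to $[a,s_0]$, some $\zeta=\zeta_L^-$ percolates at $s_0$. By Lemma \ref{sprink}, for small $q$,
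\[
\zeta[s_1]\cup\gamma(0,q)\preceq\zeta[s_2]\preceq\zeta[b]\setminus\gamma(0,q)\preceq\eta[s]\setminus\gamma(0,q).
\]
Take $u=\lceil(\log N)^{2/3}\rceil$ and $\kappa=q^{2d(u+1)+1}=N^{-o(1)}$. Since $u^{d-1}/\log N\to\infty$, Proposition \ref{isol} shows that $\omega=\zeta[s_1]$ and $\gamma=\gamma(0,q)$ satisfy the hypotheses of Lemma \ref{merge} for large $N$. Both assertions follow.

Let $d=2$. Here we use \cite[Proposition 3.5]{vdB}, which states the following. Suppose that $\la_c<\la_1<\la_2$ and that $|\calC|$ does not have an exponential tail under $\bnu_{\la_1}$. Then the $\bnu_{\la_2}$-probability of a horizontal crossing of $[0,3n]\times[0,n]$ tends to $1$ along a subsequence.

This applies to $\eta[a]$, and by Lemma \ref{sand} also to $\zeta_n^-[a]$. Put $N=2n$. Call $y$ good if $\zeta_n^-[a]$ crosses both $Ny+[0,3n]\times[0,n]$ and $Ny+[0,n]\times[0,3n]$ in the long direction. These two crossings meet in $Q_y$, and the crossings belonging to adjacent good vertices are joined. The set of good vertices is $13$-dependent. By \cite{LSS}, $\zeta_n^-[a]$ is $(N,p)$-robust for a suitable $n$. Lemma \ref{sprink} gives $\zeta_n^-[a]\preceq\eta[s]\setminus\gamma(0,q)$ for small $q$.
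\end{proof}

The events in \eqref{vol} and \eqref{rad} are not monotone, so stochastic domination is not enough for them. We now exhibit independent local switches in $\eta$ itself.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Fix $s>s_p$ and a small $\ep=\ep(d)>0$, to be chosen below. Let $N$ and $q$ be given by Proposition \ref{robust} for $p=1-\ep$. For $h>0$ let $\eta^h$ be the set of $x$ such that $\{x\}\times[0,h]$ contains no $*$ and $(x,h)\to\infty$. This subset of $\eta$ is an independent thinning of a copy of $\eta$. So it is $(N,p)$-robust if $h$ is small.

Call a block $Q$ \emph{quiet} if during $[0,h]$ it contains no $*$, no arrow enters or leaves it, and one of the following holds. Either $Q$ contains no arrows, and we say that it is \emph{off}. Or its arrows give an active path from $(x,0)$ to $(x',h)$ for all $x,x'\in Q$, and we say that it is \emph{on}. Fix $h$ so small that, in addition, each block is quiet with probability at least $1-\ep$.

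Let $\mathcal G$ be generated by the set of quiet blocks and by all marks other than the arrows in quiet blocks during $[0,h]$. Given $\mathcal G$, the quiet blocks are on independently, each with the same probability $\pi>0$. Let $\eta^0$ be the $\mathcal G$-measurable configuration obtained by switching all quiet blocks off. Then $\eta^h\subset\eta^0$, and $\eta$ is the union of $\eta^0$ and the blocks that are on and meet $\eta^0$. Call $y$ a \emph{gate} if $Q_y$ is quiet and meets an infinite cluster of $\eta^0$. For finite $D\subset\Z^d$ put $\Phi(D)=\max(\operatorname{diam}D,|D|^{(d-1)/d})$.

\begin{clm}
With probability at least $1-e^{-n}$, every finite connected set $D\ni0$ with $\Phi(D)\ge n$ contains at least $n/2$ gates.
\end{clm}

To prove this, couple the diagram with a Bernoulli set of density $p$ so that $Q_y$ meets an infinite cluster of $\eta^0$ for all $y\in I_p$. Call $y$ \emph{nice} if it is in the Bernoulli set and $Q_y$ is quiet. Every vertex of an infinite nice cluster is a gate.

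Blocks of equal parity are quiet independently. So, in a given set of size $k$, at least half of the vertices fail to be nice with probability at most $2^k(\ep^{k/4}+\ep^{k/8})$. Call a set $*$-connected if it is connected by steps of sup norm $1$. There are at most $(e9^d)^k$ such sets of size $k$ in $B_k$. If $\ep$ is small, then with probability at least $1-e^{-n}$ each of them, for every $k\ge n$, has at least $k/2$ nice vertices.

Given $D$, form $D^*$ by adding the finite nice clusters that meet $D$, together with their neighbors. Let $\Gamma$ be the set of vertices of $D^*$ adjacent to the infinite component of its complement. The set $\Gamma$ is $*$-connected \cite[Lemma 2.1]{DP} and has the same coordinate projections as $D^*$. Hence $\Gamma\subset B_{|\Gamma|}$ and, using the Loomis--Whitney inequality, $|\Gamma|\ge\Phi(D)$. By construction, a nice vertex of $\Gamma$ lies in $D$ and in an infinite nice cluster. This proves the Claim.

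Let $\calC'$ be the cluster of the origin after the blocks of all gates are switched off. If $\calC$ is finite, it does not meet the block of any gate that is on, and so $\calC=\calC'$. Given $\mathcal G$, the cluster $\calC'$ is independent of the states of the gates. With $D=\{y:Q_y\cap\calC\neq\emptyset\}$ we conclude that
\[
\P(|\calC|<\infty,\ \Phi(D)\ge n)\le e^{-n}+(1-\pi)^{n/2}.
\]
Since $|D|\ge|\calC|/N^d$, and $\operatorname{diam}D\ge n/N-1$ if $\calC\not\subset B_n$, this gives \eqref{rad} and the upper bound in \eqref{vol}.

For the lower bound let $\vartheta=\P(0\lra\infty\text{ in }\eta^h)>0$. With probability at least $\vartheta/2$, at least $\vartheta|B_m|/2$ vertices of $B_m$ are joined to $\partial B_m$ in $\eta^h$. By Harris's inequality, with probability at least $\frac12\vartheta^{2+|\partial B_m|}$ we have in addition $0\lra\partial B_m$ in $\eta^h$ and $\partial B_m\subset\eta^h$. These events involve only the $*$'s in $B_m\times[0,h]$ and the marks after time $h$. Independently of them, with probability $e^{-C|\partial B_{m+1}|}$ every vertex of $\partial B_{m+1}$ has a $*$ and no outgoing arrow during $[0,h]$, and is therefore vacant. If all this happens, then $\vartheta|B_m|/2\le|\calC|<\infty$. Taking $m$ of order $n^{1/d}$ completes the proof. The statement on slabs is part of Proposition \ref{robust}.
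\end{proof}

\section{Proof of Theorem \ref{strict}}\label{pf2}

In this section the recovery rate is $1$, the arrows have rate $\la$, and $z=2d$. Constants are absolute. Let $P$ be the transition matrix of simple random walk, and let $G=\sum_{n\ge0}P^n$. We first bound $\la_c$ from above, using a modified capacity as a Lyapunov function.

\begin{prop}\label{lac}
For $d\ge3$ we have $\la_c\le(1+G(0,0))^2/(4z)$.
\end{prop}

\begin{proof}
Put $g=1+G(0,0)$. The matrix $G+I$ is positive definite, with diagonal entries $g$. For finite $A\subset\Z^d$ define
\[
H(A)=\max\Big\{2\sum_xf(x)-\langle f,(G+I)f\rangle:\ f=0\text{ outside }A\Big\}.
\]
This is increasing in $A$, with $H(\emptyset)=0$ and $H(\{0\})=1/g$. The maximizer $f$ satisfies $(G+I)f=1$ on $A$. So $u:=1-Gf$ satisfies $u=f$ on $A$ and $Pu=u+f=(1+1_A)u$. Since $u\to1$ at infinity, the maximum principle gives $0\le u\le1$.

Use the test functions $f-f(x)1_{\{x\}}$ for $x\in A$, and $f+g^{-1}u(y)1_{\{y\}}$ for $y\notin A$. They give
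\begin{equation}\label{incr}
H(A)-H(A\setminus\{x\})\le gf(x)^2\le g,\qquad H(A\cup\{y\})-H(A)\ge u(y)^2/g .
\end{equation}
For $x\in A$ we have $\sum_{y\sim x}u(y)=2zf(x)$. Using $u(y)^2\ge4f(x)u(y)-4f(x)^2$, we get
\begin{align*}
\sum_{x\in A}\sum_{y\sim x,\,y\notin A}u(y)^2
&\ge4z\sum_{x\in A}f(x)^2-\sum_{x,y\in A,\,x\sim y}\big(4f(x)f(y)-4f(x)^2\big)\\
&=4z\sum_{x\in A}f(x)^2+2\sum_{x,y\in A,\,x\sim y}(f(x)-f(y))^2 .
\end{align*}
So, in state $A$, births increase $H$ at mean rate at least $(4z\la/g)\sum f^2$, and deaths decrease it at mean rate at most $g\sum f^2$. By \eqref{incr} all jumps of $H$ have size at most $g$.

Suppose that $4z\la>g^2$, and choose $\theta>0$ with $4z\la e^{-\theta g}\ge g^2e^{\theta g}$. For $0\le t\le g$ we have $1-e^{-\theta t}\ge\theta te^{-\theta g}$ and $e^{\theta t}-1\le\theta te^{\theta g}$. It follows that $\exp(-\theta H(\xi^0_t))$ is a supermartingale. The probability of extinction is then at most $e^{-\theta/g}<1$.
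\end{proof}

It is classical that $G(0,0)=1+1/z+O(z^{-2})$; see \cite{Kes}. Hence $(z-1)\la_c\le1+O(z^{-2})$, which is the first inequality of Theorem \ref{strict}.

\begin{rem}
Proposition \ref{lac} improves the bound $(2G(0,0)-1)/z$ of Xue \cite{Xue}, which refined that of Griffeath \cite{Gri}. For $d=3$ it gives $0.264$ in place of $0.339$. Those bounds give only $(z-1)\la_c\le1+O(1/z)$, which would not suffice here. Since $\la_c\ge1/(z-1)$ (see \cite{Li85}), we also obtain $\la_c=1/(2d-1)+O(d^{-3})$.
\end{rem}

From now on $z$ is large and
\[
T=A_0z\log z,\qquad\la=\frac{1+1/T}{z-1},
\]
where $A_0$ is a large absolute constant. We must show that $\bnu_\la$ does not percolate. Note that $z\la\le2$ and $T\le z^2$. Let $\xi_t$ be the process started with all vertices occupied, and let $\rho(t)=\P(0\in\xi_t)$.

\begin{lem}\label{dens}
We have $\E|\xi^0_t|\le3e^3$ for $t\le T$, and $\rho(T)\le C/T$, with $C$ independent of $A_0$.
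\end{lem}

\begin{proof}
Let $n_x$ be the number of occupied neighbors of $x$. For the process $\xi^0_t$ put
\[
m=\E|\xi_t^0|,\qquad Q=\E\sum_{x\in\xi_t^0}n_x,\qquad R=\E\sum_{x\notin\xi_t^0}n_x(n_x-1).
\]
The forward equations are
\[
m'=(z\la-1)m-\la Q,\qquad Q'=-2Q+2\la(zm-Q)+2\la R .
\]
Let $W=m-\frac\la{2(1+\la)}Q$. Since $Q\le zm$ and $z\la/(1+\la)\le1+1/T\le4/3$, we have $m/3\le W\le m$. Moreover
\begin{equation}\label{W}
W'=\frac{(z-1)\la-1}{1+\la}\,m-\frac{\la^2}{1+\la}R\le\frac3TW-\frac{R}{z(z-1)} .
\end{equation}
As $W(0)=1$, the first assertion follows.

By translation invariance the same relations hold for $\xi_t$, with $m=\rho(t)$ and with $Q,R$ replaced by their terms $x=0$. Let $t\ge1$. By Harris's inequality, two given neighbors of $0$ are both occupied at time $t-1$ with probability at least $\rho(t-1)^2\ge W(t)^2$. Independently, with probability at least an absolute constant $c$, during $[t-1,t]$ they have no $*$, while $0$ has a $*$ and no incoming arrow. So $R\ge cz(z-1)W^2$. Now \eqref{W} gives $(e^{3t/T}/W)'\ge c$ on $[1,T]$, and the second assertion follows.
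\end{proof}

\begin{lem}\label{conc}
Let $\varphi$ be a probability distribution on $\Z^d$ with $\max\varphi\le z^{-10}$. Then
\[
\P\big(\varphi(\xi_T)>\rho(T)+z^{-2}\big)\le Ce^{-z^2}.
\]
\end{lem}

\begin{proof}
Consider the martingale $V_t=z^4\,\E[\varphi(\xi_T)\mid\xi_t]$. By additivity of the process, a flip at $x$ at time $t$ changes it by at most $v_t(x)=z^4\,\E\varphi(\xi^x_{T-t})$. By Lemma \ref{dens}, $\max_xv_t(x)\le Cz^{-6}\le1$ and $\sum_xv_t(x)\le Cz^4$. Each vertex flips at rate at most $2$, and $e^v-1-v\le v^2$ for $|v|\le1$. Hence
\[
\E e^{V_T-V_0}\le\exp\Big(2\int_0^T\sum_xv_t(x)^2\,dt\Big)\le\exp(CTz^{-2})\le C.
\]
Now apply Markov's inequality.
\end{proof}

It remains to run the process for a further short time $S$. The configuration then consists of families descended from the points of $\xi_T$, and these families rarely touch. A similar picture underlies the total disconnectedness of the support of super-Brownian motion in high dimensions \cite{Per}. A finite time horizon and a comparison with branching random walk are also used in \cite{RV}.

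\begin{proof}[Proof of Theorem \ref{strict}]
Put $S=20\log z$ and $N=z^4$. Let $p_t$ be the law at time $t$ of the walk from $0$ that jumps to each neighbor at rate $\la$, and put $\varphi=(p_S+Pp_S)/2$. The $d$ coordinates of the walk are independent, and each jumps exactly once before time $S$ with probability $2\la Se^{-2\la S}$. Therefore
\[
\max\varphi\le\max p_S\le(1-2\la Se^{-2\la S})^d\le e^{-S/2}=z^{-10}.
\]
By Lemmas \ref{dens} and \ref{conc}, outside an event of probability $C|B_{2N}|e^{-z^2}$ the set $Y=\xi_T$ satisfies
\begin{equation}\label{goodY}
\sum_{y\in Y}\varphi(a-y)\le C/T+z^{-2}\qquad\text{for all }a\in B_{2N}.
\end{equation}

Fix such a $Y$. In the standard coupling, $\xi_{T+S}$ is contained in the set occupied at time $S$ by independent branching random walks started from the points of $Y$. Their particles die at rate $1$ and give birth onto each neighbor at rate $\la$. Let $X^y(a)$ be the number of descendants of $y$ at $a$ at time $S$.

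At time $t$ the mean number of descendants of $y$ at $a$ is $e^{(z\la-1)t}p_t(a-y)$, and $e^{(z\la-1)S}\le2$. Decompose pairs of distinct particles according to the birth at which their ancestral lines separate. This gives
\[
\sum_b\E[X^y(a)X^y(b)]\le2p_S(a-y)+4z\la S\,(p_S+Pp_S)(a-y)\le20S\varphi(a-y).
\]
By \eqref{goodY}, if $A_0$ and $z$ are large,
\begin{equation}\label{half}
z\sum_{y\in Y}\sum_b\E[X^y(a)X^y(b)]\le\tfrac12\qquad\text{for all }a\in B_{2N}.
\end{equation}

The expected number of particles in $B_{2N}$ at distance more than $z^2$ from their ancestor is at most $|B_{2N}|e^{-z^2}$, by the tail bound for the Poisson number of jumps. Suppose that there are no such particles, and that an occupied path in $B_{2N}$ joins $B_N$ to $\partial B_{2N}$. Let $a_1$ be its first vertex. Given $a_i$, choose $y_i$ with $X^{y_i}(a_i)>0$. Let $b_i$ be the last vertex of the path with $X^{y_i}(b_i)>0$, and let $a_{i+1}$ be the next vertex, if there is one.

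The $y_i$ are distinct and $|a_i-b_i|\le2z^2$, so there are at least $N/(2z^2+1)\ge z^2/3$ of them. Distinct families are independent. By \eqref{half}, the expected number of such chains with $\lceil z^2/3\rceil$ families is at most $|B_N|2^{-z^2/3}$. Altogether,
\begin{equation}\label{cross}
\P(B_N\lra\partial B_{2N}\text{ in }\xi_{T+S})\le C|B_{2N}|\,2^{-z^2/3}.
\end{equation}

Finally, let $\omega$ be the set of $x$ from which an active path reaches time $T+S$, or reaches $\partial B_N(x)$ earlier. Then $\omega\supset\eta$, and $\omega$ is $2N$-dependent. By duality, the set of $x$ from which time $T+S$ is reached has the law of $\xi_{T+S}$. The second alternative has probability at most $(2(T+S))^N/N!\le e^{-z^2}$. So \eqref{cross} also holds for $\omega$, with a larger $C$.

Since $|B_{2N}|=e^{O(z\log z)}$, the bound is below $100^{-d}$ for large $d$. By Lemma \ref{fs}, $\eta$ does not percolate. Hence $(z-1)\la_p\ge1+1/(A_0z\log z)$, which together with Proposition \ref{lac} proves the theorem.
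\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AG} Aizenman, M. and Grimmett, G. (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} \textbf{63}.
\bibitem{Bee} Beekenkamp, T. (2018). Sharpness of the percolation phase transition for the contact process on $\Z^d$. arXiv:1807.05591.
\bibitem{BT} Benjamini, I. and Tassion, V. (2017). Homogenization via sprinkling. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{53}.
\bibitem{vdB} van den Berg, J. (2011). Sharpness of the percolation transition in the two-dimensional contact process. \emph{Ann. Appl. Probab.} \textbf{21} 374--395.
\bibitem{BBH} van den Berg, J., Bj\"ornberg, J. E. and Heydenreich, M. (2015). Sharpness versus robustness of the percolation transition in 2d contact processes. \emph{Stochastic Process. Appl.} \textbf{125} 513--537.
\bibitem{BG} Bezuidenhout, C. and Grimmett, G. (1990). The critical contact process dies out. \emph{Ann. Probab.} \textbf{18} 1462--1482.
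\bibitem{BHS} Broman, E. I., H\"aggstr\"om, O. and Steif, J. E. (2006). Refinements of stochastic domination. \emph{Probab. Theory Related Fields} \textbf{136}.
\bibitem{Cerf} Cerf, R. (2015). A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} \textbf{43}.
\bibitem{DS} Dembin, B. and Severo, F. Supercritical sharpness for Voronoi percolation. arXiv:2311.00555.
\bibitem{DP} Deuschel, J.-D. and Pisztora, A. (1996). Surface order large deviations for high-density percolation. \emph{Probab. Theory Related Fields} \textbf{104}.
\bibitem{DERST} Diskin, S., Easo, P., Radhakrishnan, R. R., Sudakov, B. and Tassion, V. (2026). Supercritical sharpness of percolation. arXiv:2603.03257.
\bibitem{DGRS} Duminil-Copin, H., Goswami, S., Rodriguez, P.-F. and Severo, F. (2023). Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} \textbf{172}.
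\bibitem{DRT1} Duminil-Copin, H., Raoufi, A. and Tassion, V. (2019). Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} \textbf{189}.
\bibitem{DRT2} Duminil-Copin, H., Raoufi, A. and Tassion, V. (2019). Exponential decay of connection probabilities for subcritical Voronoi percolation in $\mathbb R^d$. \emph{Probab. Theory Related Fields} \textbf{173}.
\bibitem{FJ} Fernley, J. and Jacob, E. (2026). Percolation of the contact process on the regular tree. arXiv:2609.09972.
\bibitem{Gri} Griffeath, D. (1983). The binary contact path process. \emph{Ann. Probab.} \textbf{11}.
\bibitem{GM} Grimmett, G. and Marstrand, J. M. (1990). The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} \textbf{430}.
\bibitem{Kes} Kesten, H. (1964). On the number of self-avoiding walks. II. \emph{J. Math. Phys.} \textbf{5}.
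\bibitem{KZ} Kesten, H. and Zhang, Y. (1990). The probability of a large finite cluster in supercritical Bernoulli percolation. \emph{Ann. Probab.} \textbf{18}.
\bibitem{LP} Last, G. and Penrose, M. (2018). \emph{Lectures on the Poisson Process}. Cambridge Univ. Press.
\bibitem{Li85} Liggett, T. M. (1985). \emph{Interacting Particle Systems}. Springer.
\bibitem{Li99} Liggett, T. M. (1999). \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer.
\bibitem{LSS} Liggett, T. M., Schonmann, R. H. and Stacey, A. M. (1997). Domination by product measures. \emph{Ann. Probab.} \textbf{25}.
\bibitem{LS} Liggett, T. M. and Steif, J. E. (2006). Stochastic domination: the contact process, Ising models and FKG measures. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{42}.
\bibitem{OSSS} O'Donnell, R., Saks, M., Schramm, O. and Servedio, R. (2005). Every decision tree has an influential variable. \emph{Proc. 46th IEEE FOCS}.
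\bibitem{Per} Perkins, E. (2002). Dawson--Watanabe superprocesses and measure-valued diffusions. \emph{Lecture Notes in Math.} \textbf{1781}. Springer.
\bibitem{RV} R\'ath, B. and Valesin, D. On the threshold of spread-out contact process percolation. arXiv:1912.09825.
\bibitem{Xue} Xue, X. (2018). An improved upper bound for critical value of the contact process on $\Z^d$ with $d\ge3$. arXiv:1802.02394.
\end{thebibliography}

\end{document}
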